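\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nA}[1]{\lVert #1\rVert_A}

\title{Query complexity of volume and small random convex programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the query complexity of the following problem.

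\emph{Volume by optimization:} A convex body $K\subset\RR^n$ is given by an oracle that maximizes linear functions over it. Estimate its volume to within a factor $1\pm\varepsilon$.

We show that $n^2/\varepsilon^2$ queries are necessary and sufficient, up to logarithmic factors. The upper bound holds for bodies in arbitrary position. It improves by a factor $n^2$ on the bound obtained by simulating the best membership oracle algorithm. The same number of queries produces a point within total variation distance $\varepsilon$ of uniform.

The algorithm uses no random walk and no rounding. We express the logarithm of the volume through the expected squared distance from a Gaussian vector to a convex set of dimension $\Ot(n)$, namely the set of low-degree trigonometric surfaces that lie in $K$. This formula is a quantitative form of the dimensional reduction of Parisi and Sourlas. The lower bound uses a cross-polytope whose faces carry small pyramids of random heights.
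\end{abstract}

\section{Introduction}\label{sec:intro}

Our subject is the following problem.

\paragraph{Volume by optimization.}
The input is a convex body $K\subset\RR^n$, together with radii such that $B(0,r)\subseteq K\subseteq B(0,R)$, and a number $0<\varepsilon\le 1/2$. The body is accessed through an \emph{optimization oracle}: a query is a vector $c\in\RR^n$, and the answer is a point of $K$ that maximizes $\ip{c}{x}$. A randomized algorithm must output a number between $(1-\varepsilon)\vol K$ and $(1+\varepsilon)\vol K$ with probability at least $2/3$. How many queries does it need?

\medskip
Sampling and volume computation have had polynomial algorithms since the work of Dyer, Frieze and Kannan~\cite{DFK}, but the right exponents have been hard to find. Goyal, Rademacher and Vempala~\cite{GRV} raised the question for sampling, motivated by its role in volume computation and optimization. Like most of the literature, they assume that the body is given by a membership oracle.

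Many bodies are not presented that way. For the convex hull of a list of points, a zonotope, or the matching polytope of a graph, the easy operation is to maximize a linear function. An optimization oracle also passes directly to linear images, Minkowski sums and convex hulls of unions. The two oracles are polynomially equivalent~\cite{GLS}, but the translation has a price. One membership or separation query can be answered with $\Ot(n)$ optimization queries~\cite{LSW,LSV}, and this is optimal up to logarithmic factors~\cite{V26}. Throughout, $\Ot$ hides a fixed power of $\log(nR/(r\varepsilon))$.

Here is what the translation gives. The volume of any convex body can be estimated with $\Ot(n^3/\varepsilon^2)$ membership queries~\cite{CV,LPST}, and hence with $\Ot(n^4/\varepsilon^2)$ optimization queries. Even a random walk that needed only $n$ separation queries per sample, used inside an annealing scheme that needed only $n$ samples, would lead to $n^3$. We will show that the right answer for constant $\varepsilon$ is $n^2$, which is the cost of just $n$ membership tests.

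\subsection{Related work}

With a membership oracle, the bound $\Ot(n^3/\varepsilon^2)$ is due to Cousins and Vempala~\cite{CV} for well-rounded bodies. Liu, Peng, Stepin and Tang~\cite{LPST} extended it to all bodies by showing that isotropic rounding has query complexity $n^3$, up to logarithmic factors. Rademacher and Vempala~\cite{RV} proved a nearly quadratic lower bound for volume. Vempala~\cite{V26} recently proved one for sampling and for optimization, by carrying out the approach through product partitions proposed in~\cite{GRV}. The hard bodies in \cite{RV,V26} are parallelepipeds. They are described by $n^2$ numbers, while one answer of an optimization oracle consists of $n$ numbers, so we need a different construction.

Parisi and Sourlas~\cite{PS} discovered that the solution of a certain nonlinear elliptic equation in the plane, driven by white noise, has at each point a Gibbs distribution. Rigorous versions are due to Klein, Landau and Perez~\cite{KLP} and to Albeverio, De Vecchi and Gubinelli~\cite{ADG}, and their proofs use supersymmetry. This phenomenon is the starting point of our algorithm. We need it on a small torus, for a field with few Fourier modes, with hard constraints and with explicit error bounds, and we prove such a version from scratch.

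Counting by optimizing a random objective is an old idea. Barvinok and Samorodnitsky~\cite{BS} estimate the size of a subset of the Boolean cube by its distance from a random point, and Hazan and Jaakkola~\cite{HJ} bound partition functions by randomly perturbed maxima. With low-dimensional perturbations these methods give coarse estimates, and not a factor $1\pm\varepsilon$.

We use two further tools: the multilevel Monte Carlo method of Heinrich~\cite{Hei} and Giles~\cite{Gil}, and the algorithm of Dong, Jiang, Lee, Padmanabhan and Ye~\cite{DJLPY} for minimizing a sum of convex functions that each depend on few variables.

\subsection{Our results}

\begin{theorem}\label{thm:upper}
The volume of any convex body $B(0,r)\subseteq K\subseteq B(0,R)$ can be estimated to within a factor $1\pm\varepsilon$, with probability at least $2/3$, using $\Ot(n^2/\varepsilon^2)$ optimization queries.
\end{theorem}

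This is optimal in $n$ and $\varepsilon$ jointly.

\begin{theorem}\label{thm:lower}
Let $n$ be sufficiently large and $2^{-n/4}\le\varepsilon\le1/2$. Every randomized algorithm for volume by optimization makes
\[
\Omega\!\left(\frac{n^2}{\varepsilon^2\log^4(n/\varepsilon)}\right)
\]
queries in the worst case. This holds even for polytopes with $R/r=\sqrt n$ whose number of vertices is polynomial in $n/\varepsilon$.
\end{theorem}

The method also gives a sampler.

\begin{theorem}\label{thm:sampling}
For any convex body $B(0,r)\subseteq K\subseteq B(0,R)$, a point within total variation distance $\varepsilon$ of the uniform distribution on $K$ can be generated with $\Ot(n^2/\varepsilon^2)$ optimization queries.
\end{theorem}

We do not know whether the exponent of $n$ in Theorem~\ref{thm:sampling} is optimal. All three theorems count oracle calls, with exact real arithmetic between calls. The powers of the logarithm in the upper bounds are large, and we have not tried to reduce them.

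\subsection{Techniques}

After scaling, the volume of $K$ is essentially its Gaussian measure $\gamma(K)$. Consider maps from a two-dimensional torus to $\RR^n$ whose coordinates are trigonometric polynomials of polylogarithmic degree. Think of such a map as a surface. The surfaces that lie in $K$ form a convex set of dimension $\Ot(n)$. Draw a Gaussian random surface, and let $W$ be half its squared distance to this set. For the right choice of the Gaussian and of the norm,
\begin{equation}\label{eq:informal}
\frac{\E W}{\text{area of the torus}}\approx-\log\gamma(K),
\end{equation}
with an additive error that is polynomially small (Theorem~\ref{thm:formula}). The proof applies Gaussian integration by parts to translations of the torus.

The variance of $W$ is $\Ot(n)$, so $\Ot(n/\varepsilon^2)$ independent values suffice. But an accurate value is expensive. It requires keeping the surface inside $K$ at about $n/\varepsilon$ points, and each point costs $\Ot(n)$ queries. We therefore consider the relaxation in which the constraint is imposed only on a grid of $m$ points. It costs $\Ot(nm)$ queries. Its error is quadratic in the mesh of the grid, which in two dimensions means $\Ot(n/m)$ (Lemma~\ref{lem:grid}). Convexity turns this bound on the error into the same bound on the \emph{variance} of the error (Lemma~\ref{lem:variance}). Thus cost times variance is $\Ot(n^2)$ at every resolution, and a telescoping sum over resolutions proves Theorem~\ref{thm:upper}.

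For the lower bound, the heights of the pyramids are functions of independent exponential variables with a common rate. Changing the rate by about $\varepsilon/n$ changes the volume by a factor $1+\varepsilon$. Given the answers so far, the hidden variables remain independent. As a result, each query can be simulated from a single exponential variable.

\subsection{Organization}
Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:reduction} proves dimensional reduction for smooth potentials, and Section~\ref{sec:formula} derives~\eqref{eq:informal} from it. The volume algorithm is in Section~\ref{sec:algorithm}. The lower bound, which can be read on its own, is in Section~\ref{sec:lower}. Appendix~\ref{sec:sampling} treats sampling.

\section{Preliminaries}\label{sec:prelims}

We write $e_1,\dots,e_n$ for the standard basis of $\RR^n$, $\gamma$ for the standard Gaussian measure, and $\gamma_K$ for $\gamma$ conditioned on $K$. The support function is $h_K(c)=\max_{x\in K}\ip{c}{x}$. One optimization query gives its value and a subgradient. Norms of matrices and of higher derivatives are operator norms. The letter $C$ denotes absolute constants.

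\paragraph{The torus.}
Let $p\ge5$ be an integer, to be chosen in Section~\ref{sec:formula}, and put
\[
L=20p^2,\qquad \TT=\RR^2/L\ZZ^2,\qquad a=L^2 .
\]
We use the differential operators
\[
A=(1-\Delta)^p,\qquad N=4\pi p\,(1-\Delta)^{p-1},
\]
which act coordinatewise on $\RR^n$-valued functions on $\TT$ or on $\RR^2$. The Sobolev space $H^p$ carries the inner product $\ip{\psi}{\psi'}_A=\int\ip{\psi}{A\psi'}$. The norm $\nA{\cdot}$ dominates the $L^2$ norm. Cauchy--Schwarz in Fourier space gives $\sup|\psi|\le C\nA\psi$ on $\TT$, and $\sup|\psi|\le\nA\psi$ on $\RR^2$.

Let $(\chi_k)$, for $k\in(2\pi/L)\ZZ^2$, be the real orthonormal Fourier basis of $L^2(\TT)$. It consists of a constant, and a cosine and a sine for each pair $\pm k\neq0$. Our source of randomness is the Gaussian field
\begin{equation}\label{eq:eta}
\eta=\sum_k\sigma_k\,\xi_k\,\chi_k,\qquad \sigma_k^2=4\pi p\,(1+|k|^2)^{-p-1},
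\end{equation}
where the $\xi_k\in\RR^n$ are independent with law $\gamma$. Its law is invariant under translations of $\TT$. Since $\sum_k\sigma_k(1+|k|)<\infty$, the series converges in $C^1$ almost surely.

\paragraph{Low frequencies.}
Let $\cP$ be the space of maps $\TT\to\RR^n$ that use only frequencies $|k|\le1$. There are at most $(L/\pi+1)^2\le a$ such frequencies, so Cauchy--Schwarz gives
\begin{equation}\label{eq:bernstein}
|\varphi(z)|\le\nA\varphi,\qquad \|\nabla\varphi(z)\|\le\nA\varphi\qquad(\varphi\in\cP,\ z\in\TT).
\end{equation}
Write $\psi^\circ$ for the part of $\psi$ that lies in $\cP$. In the Fourier basis of $\cP$, normalized for $\nA\cdot$, the coordinates of $\eta^\circ$ are independent centered Gaussians of variance at most $4\pi p$. In particular,
\begin{equation}\label{eq:theta}
\E\nA{\eta^\circ}^2\le\Theta:=4\pi p\,a\,n .
\end{equation}

\paragraph{Decomposable minimization.}
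We will use the main theorem of~\cite{DJLPY}.

\begin{theorem}[Dong, Jiang, Lee, Padmanabhan and Ye]\label{thm:DJLPY}
Let $f_1,\dots,f_m\colon\RR^d\to\RR$ be convex and $L_0$-Lipschitz, each given by a first-order oracle. Suppose that $f_i$ depends on a known set of $d_i$ coordinates, and that $\sum_i f_i$ has a minimizer of norm at most $R_0$. Put $d_*=\sum_i d_i$. Then a point that minimizes $\sum_i f_i$ to within $\delta L_0R_0$ can be found with a total of $O(d_*\log(d_*/\delta))$ calls to the individual oracles.
\end{theorem}

\section{Dimensional reduction on the torus}\label{sec:reduction}

In this section $f\colon\RR^n\to\RR$ is smooth and convex, and its derivatives of orders one, two and three are bounded by $M\ge1$. Let $V(x)=f(x)+|x|^2/2$, and let $\pi_f$ be the probability measure with density proportional to $e^{-V}$. The functional
\[
J(\psi)=\tfrac12\nA\psi^2+\int_\TT f(\eta+\psi),\qquad\psi\in H^p,
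\]
is strongly convex. Let $\psi$ be its minimizer, and put $\varphi=\eta+\psi$. Then
\begin{equation}\label{eq:EL}
A\psi+\nabla f(\varphi)=0 .
\end{equation}

\begin{theorem}[dimensional reduction]\label{thm:reduction}
For every smooth $F\colon\RR^n\to\RR$ whose first two derivatives are bounded by $M$,
\[
\Bigl|\E F(\varphi(0))-\int F\,d\pi_f\Bigr|\le CnM^3a\,e^{-p}.
\]
Moreover,
\[
\Bigl|\frac{\E\min J}{a}+\log\int e^{-f}d\gamma\Bigr|\le CnM^3a\,e^{-p}.
\]
\end{theorem}

The plan is to show that $\varphi(0)$ nearly satisfies the integration by parts formula that characterizes $\pi_f$.

Put $H(z)=\nabla^2f(\varphi(z))$. Since $H\succeq0$, the symmetric operator $A+H$ on $\TT$ has an inverse $\cR\colon H^{-p}\to H^p$ of norm at most one. By~\eqref{eq:EL} and the implicit function theorem, the map $\eta\mapsto\varphi$ is twice continuously differentiable on continuous functions, with
\begin{equation}\label{eq:response}
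D\varphi[v]=v-\cR Hv,\qquad D^2\varphi[v,v']=-\cR\,\nabla^3f(\varphi)\bigl[D\varphi[v],D\varphi[v']\bigr].
\end{equation}
Both derivatives are bounded in the supremum norm, uniformly in $\eta$. For $v\in H^p$ we have $D\varphi[v]=\cR Av$.

We may also regard $H$ as a periodic function on the plane. Let $G\in H^p(\RR^2)$ be the matrix-valued solution of
\begin{equation}\label{eq:green}
(A+H)G=\delta_0 I\quad\text{on }\RR^2 .
\end{equation}
The rate at which $G$ decays does not depend on the size of $H$. The proof is the argument of Combes and Thomas~\cite{CT}.

\begin{lemma}\label{lem:decay}
$\|G(w)\|\le2e^{-|w|/(5p)}$ for all $w\in\RR^2$.
\end{lemma}
\begin{proof}
For $b\in\mathbb C^2$ with $|b|\le1/(5p)$, let $A_b$ be the operator with symbol $(1+(k+ib)\cdot(k+ib))^p$. We have
\[
\Bigl|\frac{1+(k+ib)\cdot(k+ib)}{1+|k|^2}-1\Bigr|\le\frac{2|k||b|+|b|^2}{1+|k|^2}\le2|b|.
\]
So the ratio of the symbols of $A_b$ and $A$ is within $e^{2/5}-1<1/2$ of one. Hence $\operatorname{Re}\ip{v}{(A_b+H)v}\ge\frac12\nA v^2$ for complex-valued $v$. By Lax--Milgram, $(A_b+H)^{-1}\colon H^{-p}\to H^p$ exists and has norm at most $2$, and it is analytic in $b$. Thus $G_b=(A_b+H)^{-1}\delta_0I$ satisfies $\|G_b(w)\|\le2$.

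For purely imaginary $b$ we have $A_b+H=e^{b\cdot w}(A+H)e^{-b\cdot w}$, and so $G_b(w)=e^{b\cdot w}G(w)$. By analytic continuation the last identity holds for all our $b$. Take $b=w/(5p|w|)$.
\end{proof}

The next lemma relates correlations to $G$. In the physics literature, relations of this kind are Ward identities of the Parisi--Sourlas supersymmetry. We derive it directly.

\begin{lemma}[Ward identity]\label{lem:ward}
Let $g_1,g_2\colon\RR^n\to\RR$, where $g_1$ is $C^1$ with bounded gradient and $g_2$ is $C^2$ with bounded first and second derivatives. Put
\[
\Gamma(z)=\E\bigl[g_1(\varphi(0))\,g_2(\varphi(z))\bigr],\qquad
\rho(w)=\E\bigl[\nabla g_2(\varphi(w))^{T}G(w)\nabla g_1(\varphi(0))\bigr].
\]
Then $\Gamma$ is $C^1$ and
\[
\nabla\Gamma(z)=-2\pi\sum_{w\in z+L\ZZ^2}w\,\rho(w).
\]
\end{lemma}
\begin{proof}
We treat the derivative $\partial_1$ in the first coordinate; the other is the same. Regard $X=g_1(\varphi(0))$ and $Y=g_2(\varphi(z))$ as functions of $\eta$. Translating $\eta$ translates $\varphi$, so $\partial_1Y=DY[\partial_1\eta]$. Expand $\eta$ by~\eqref{eq:eta} and integrate by parts in each Gaussian coordinate:
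\[
\partial_1\Gamma(z)=\sum_{k,i}\sigma_k^2\;\E\Bigl[DX[\chi_ke_i]\,DY[\partial_1\chi_ke_i]+X\,D^2Y[\chi_ke_i,\partial_1\chi_ke_i]\Bigr].
\]
The sum converges absolutely by~\eqref{eq:response}. The terms with $D^2Y$ for the cosine and the sine of one frequency cancel, because $D^2Y$ is symmetric and $\partial_1$ is antisymmetric on their span.

Let $\bar G=\cR\,\delta_0I$ be the Green function on the torus. By symmetry of $\cR$, we have $DX[v]=\ip{\bar G\,\nabla g_1(\varphi(0))}{v}_A$. Also $\sigma_k^2(1+|k|^2)^{2p}$ is the symbol of $N$. Therefore
\[
A\sum_{k,i}\sigma_k^2\,DX[\chi_ke_i]\,\partial_1\chi_ke_i=N\partial_1\bar G\,\nabla g_1(\varphi(0)),
\]
and since $D\varphi=\cR A$,
\begin{equation}\label{eq:ward1}
\partial_1\Gamma(z)=\E\bigl[\nabla g_2(\varphi(z))^{T}\,(\cR N\partial_1\bar G)(z)\,\nabla g_1(\varphi(0))\bigr].
\end{equation}

On the plane, multiplication by $w_1$ commutes with $H$ and annihilates $\delta_0$. Its commutator with $A$ is $[A,w_1]=-2p(1-\Delta)^{p-1}\partial_1=-\frac1{2\pi}N\partial_1$. So~\eqref{eq:green} gives
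\[
(A+H)(w_1G)=-\tfrac1{2\pi}N\partial_1G .
\]
By Lemma~\ref{lem:decay} we can sum this identity and~\eqref{eq:green} over the translates by $L\ZZ^2$, as distributions. The sums of the translates of $G$ and of $w_1G$ are bounded, and their equations then place them in $H^p(\TT)$. The first sum is therefore $\bar G$, and the second is $-\frac1{2\pi}\cR N\partial_1\bar G$. Substitute this in~\eqref{eq:ward1}.
\end{proof}

The following step is where we use that the torus has dimension two.

\begin{lemma}\label{lem:stein}
There is a random matrix $\cE$ with $\|\cE\|\le CMa\,e^{-p}$ such that, for every $C^1$ function $g$ with bounded gradient,
\[
\E\bigl[g(\varphi(0))\,\nabla V(\varphi(0))\bigr]=\E\bigl[(I+\cE)\nabla g(\varphi(0))\bigr].
\]
\end{lemma}
\begin{proof}
We need a vector field $U$ on $\TT$ with
\[
\operatorname{div}U=\delta_0-\frac1a,\qquad \int_\TT|U|\le CL,\qquad U(w)=\frac{w}{2\pi|w|^2}-\frac{w}{2a}\quad\text{for }|w|\le L/4 .
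\]
By scaling, it is enough to construct it on the torus of side one. There the gradient of the Green function of the Laplacian has the required divergence. On the disc $|w|<1/2$ it differs from the stated formula by a smooth divergence-free field, which is the rotated gradient of a smooth function. Multiply that function by a cutoff that is supported in the disc and equals one for $|w|\le1/4$, and subtract the rotated gradient of the product.

Extend $U$ periodically and write
\[
2\pi\,U(w)\cdot w=P(w)+\theta(w),\qquad P(w)=1-\frac{\pi|w|^2}{a}.
\]
Then $\theta$ vanishes for $|w|\le L/4$. Its absolute integral over the square of side $L$ centered at $Lm$, for $m\in\ZZ^2$, is at most $Ca(1+|m|)^2$. On the part of this square where $\theta\ne0$ we have $|w|/(5p)\ge p\max(1,\|m\|_\infty)$. By Lemma~\ref{lem:decay}, the matrix
\[
\cE=\int_{\RR^2}\theta\,(I+H)\,G
\]
satisfies the claimed bound.

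Apply Lemma~\ref{lem:ward} with $g_1=g$ and $g_2=\partial_iV$, so that $\nabla g_2(\varphi)=(I+H)e_i$. This gives
\begin{equation}\label{eq:pair}
\Gamma(0)-\frac1a\int_\TT\Gamma=-\int_\TT U\cdot\nabla\Gamma=\int_{\RR^2}(P+\theta)\rho .
\end{equation}
We have $AP=P+4\pi p/a$. The decay of $G$ lets us test~\eqref{eq:green} against $P$, and we get
\[
\int_{\RR^2}P\,(I+H)G=I-\frac{4\pi p}{a}\int_{\RR^2}G .
\]
So the right side of~\eqref{eq:pair} equals
\begin{equation}\label{eq:right}
\E\Bigl[e_i^T\Bigl(I+\cE-\frac{4\pi p}{a}\int_{\RR^2}G\Bigr)\nabla g(\varphi(0))\Bigr].
\end{equation}

Next, integrating~\eqref{eq:EL} over $\TT$ shows that the mean of $\nabla V(\varphi)$ over $\TT$ equals the mean $\bar\eta$ of $\eta$. The vector $\bar\eta$ is Gaussian with covariance $(4\pi p/a)I$ and is independent of the other modes. Integration by parts in $\bar\eta_i$ gives
\[
\frac1a\int_\TT\Gamma=\E\bigl[g(\varphi(0))\,\bar\eta_i\bigr]=\frac{4\pi p}{a}\,\E\Bigl[e_i^T\Bigl(\int_\TT\bar G\Bigr)\nabla g(\varphi(0))\Bigr].
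\]
Since $\int_\TT\bar G=\int_{\RR^2}G$, this cancels the last term of~\eqref{eq:right}. What remains of~\eqref{eq:pair} is $\Gamma(0)=\E[e_i^T(I+\cE)\nabla g(\varphi(0))]$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:reduction})]
Let $X_t^x$ solve $dX=-\nabla V(X)\,dt+\sqrt2\,dB$ with $X_0=x$, and put $F_t(x)=\E F(X_t^x)$. We have $\nabla^2V\succeq I$ and $\|\nabla^3V\|\le M$. Differentiating the equation in $x$ once and then twice gives
\[
\|D_xX_t^x\|\le e^{-t},\qquad \|D^2_xX_t^x\|\le M\int_0^te^{-(t-s)}e^{-2s}\,ds\le Me^{-t}.
\]
Hence $\|\nabla F_t\|\le Me^{-t}$ and $\|\nabla^2F_t\|\le2M^2e^{-t}$. Since $\pi_f$ is invariant for the diffusion, $\E F_t(\varphi(0))$ tends to $\int F\,d\pi_f$. Apply Lemma~\ref{lem:stein} to the partial derivatives of $F_t$:
\[
\frac{d}{dt}\E F_t(\varphi(0))=\E\bigl[(\Delta F_t-\nabla V\cdot\nabla F_t)(\varphi(0))\bigr]=-\E\tr\bigl(\cE\,\nabla^2F_t(\varphi(0))\bigr).
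\]
Integrating over $t\ge0$ proves the first claim.

For the second, replace $f$ by $\lambda f$ with $0\le\lambda\le1$, and let $J_\lambda$ and $\varphi_\lambda$ be the corresponding functional and field. By the envelope theorem and translation invariance,
\[
\frac{d}{d\lambda}\,\frac{\E\min J_\lambda}{a}=\E f(\varphi_\lambda(0)),\qquad\text{while}\qquad
-\frac{d}{d\lambda}\log\int e^{-\lambda f}d\gamma=\int f\,d\pi_{\lambda f}.
\]
Both differentiated functions vanish at $\lambda=0$. Use the first claim with $F=f$ and integrate over $\lambda$.
\end{proof}

\section{A formula for the Gaussian measure of a convex body}\label{sec:formula}

From now on $\kappa\ge n$ is a parameter larger than a suitable absolute constant, and
\[
p=\lceil500\log\kappa\rceil .
\]
Thus $L$ and $a$ are polylogarithmic in $\kappa$.

\begin{definition}
A convex body $K$ is \emph{$\kappa$-bounded} if $B(c,1/\kappa)\subseteq K\subseteq B(0,\kappa)$ for some point $c$. For such a body and a set $S\subseteq\TT$, let
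\[
W_S=\min\bigl\{\tfrac12\nA{\varphi-\eta^\circ}^2\;:\;\varphi\in\cP,\ \varphi(z)\in K\text{ for all }z\in S\bigr\},
\]
and let $\varphi_S$ be the minimizer.
\end{definition}

We will often compare with the constant map $c$. Put
\begin{equation}\label{eq:u}
u=\nA{\eta^\circ}+\kappa L,\qquad\text{so that}\qquad \nA{c-\eta^\circ}\le u\quad\text{and}\quad\E u^4\le\kappa^5 .
\end{equation}

\begin{theorem}\label{thm:formula}
If $K$ is $\kappa$-bounded, then
\[
\Bigl|\frac{\E W_\TT}{a}+\log\gamma(K)\Bigr|\le\frac1\kappa .
\]
Also $\bigl|\E F(\varphi_\TT(0))-\int F\,d\gamma_K\bigr|\le1/\kappa$ for every smooth $F\colon\RR^n\to[0,1]$ whose first two derivatives are bounded by $1$.
\end{theorem}
\begin{proof}
Put $\Lambda=\kappa^{30}$. Let $f$ be the convolution of $\Lambda\dist(\cdot,K)$ with the centered Gaussian of covariance $\Lambda^{-4}I$. This function is convex and $\Lambda$-Lipschitz, and it differs from $\Lambda\dist(\cdot,K)$ by at most $\sqrt n/\Lambda$. It satisfies the assumptions of Section~\ref{sec:reduction} with $M=2\Lambda^5$. By the choice of $p$, both errors in Theorem~\ref{thm:reduction} are at most $\kappa^{-4}$. Three comparisons remain.

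\paragraph{The measures.}
For $t\ge0$ and $x\in K$, the point $(x+tb+\kappa tc)/(1+\kappa t)$ lies in $K$ whenever $|b|\le1$, since it is a convex combination of $x$ and $c+b/\kappa$. In other words,
\begin{equation}\label{eq:shrink}
\dist(y,K)\le t\quad\Longrightarrow\quad\frac{y+\kappa tc}{1+\kappa t}\in K .
\end{equation}
So the $t$-neighborhood of $K$ lies in the image of $K$ under $x\mapsto x+\kappa t(x-c)$. This map has Jacobian at most $e^{\kappa^2t}$, and on $K$ it multiplies the Gaussian density by at most $e^{2\kappa^3t}$. Therefore
\[
\gamma(K)\le\int e^{-\Lambda\dist(x,K)}d\gamma(x)\le\gamma(K)\int_0^\infty\Lambda e^{-\Lambda t+3\kappa^3t}\,dt=\frac{\gamma(K)}{1-3\kappa^3/\Lambda}.
\]
It follows that $\log\int e^{-f}d\gamma$ is within $\kappa^{-4}$ of $\log\gamma(K)$, and that $\pi_f$ is within $\kappa^{-4}$ of $\gamma_K$ in total variation.

\paragraph{The high frequencies.}
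For $\psi\in\cP$ define
\[
J^\circ(\psi)=\tfrac12\nA\psi^2+\Lambda\int_\TT\dist(\eta^\circ+\psi,K).
\]
On $\cP$ we have $|J-J^\circ|\le\tau$, where $\tau=\Lambda\int_\TT|\eta-\eta^\circ|+a\sqrt n/\Lambda$. Since
\[
\E\int_\TT|\eta-\eta^\circ|^2=n\sum_{|k|>1}\sigma_k^2\le Cnpa\,2^{-p},
\]
we get $\E\tau\le\kappa^{-5}$. For a general $\psi=\psi^\circ+\psi'$ we have $\int_\TT|\psi'|\le L\,2^{-p/2}\nA{\psi'}$, and so
\[
J(\psi)\ge J(\psi^\circ)+\tfrac12\nA{\psi'}^2-\Lambda L\,2^{-p/2}\nA{\psi'}\ge J(\psi^\circ)-\Lambda^2a\,2^{-p}.
\]
Hence $\E|\min J-\min J^\circ|\le\kappa^{-4}$.

\paragraph{The penalty.}
Clearly $\min J^\circ\le W_\TT$. For the other direction, let $\omega-\eta^\circ$ minimize $J^\circ$, and let $t=\max_z\dist(\omega(z),K)$. Comparison with the constant map gives $\min J^\circ\le u^2/2$, so $\nA\omega\le2u$. By~\eqref{eq:bernstein}, $\omega$ is $2u$-Lipschitz and $t\le3u$. Thus $\dist(\omega,K)\ge t/2$ on a disc of radius $t/(4u)<1$, and
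\[
\Lambda\cdot\frac t2\cdot\frac{\pi t^2}{16u^2}\le\frac{u^2}2,\qquad\text{which gives}\qquad t\le2u^{4/3}\Lambda^{-1/3}.
\]
By~\eqref{eq:shrink}, the map $(\omega+\kappa tc)/(1+\kappa t)$ takes all its values in $K$. Convexity of the squared norm now gives
\[
W_\TT\le\tfrac12\nA{\omega-\eta^\circ}^2+\tfrac12\kappa tu^2\le\min J^\circ+\kappa u^4\Lambda^{-1/3}.
\]
The last term has expectation at most $\kappa^{-4}$.

\medskip
We have shown that $\E|W_\TT-\min J|\le2\kappa^{-4}$, and the first claim follows from Theorem~\ref{thm:reduction}. For the second, let $\psi$ minimize $J$ and put $\varphi=\eta+\psi$. Strong convexity gives
\[
\tfrac12\nA{\varphi_\TT-\eta^\circ-\psi}^2\le J(\varphi_\TT-\eta^\circ)-\min J\le W_\TT+\tau-\min J .
\]
Together with the bound on $\eta-\eta^\circ$, this yields $\E|\varphi_\TT(0)-\varphi(0)|\le C\kappa^{-2}$. Apply Theorem~\ref{thm:reduction} to $F$.
\end{proof}

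\section{The volume algorithm}\label{sec:algorithm}

Let $K$ be $\kappa$-bounded. For $j\ge0$ let $S_j\subset\TT$ be the square grid of mesh $2^{-j}L$ through the origin. It has $4^j$ points. Let $S_{-1}=\emptyset$. We abbreviate $W_j=W_{S_j}$ and $\varphi_j=\varphi_{S_j}$, so that $W_{-1}=0$, and we put
\[
s_j=a^2\,4^{-j-1}.
\]
The map $\varphi_S$ is the Euclidean projection of $\eta^\circ$ onto a convex set, and this set shrinks as $S$ grows. Hence
\begin{equation}\label{eq:nested}
\nA{\varphi_{S'}-\varphi_S}^2\le2(W_{S'}-W_S)\qquad\text{for }S\subseteq S'.
\end{equation}

The bound in the next lemma does not depend on the shape of $K$. This is why the algorithm needs no rounding.

\begin{lemma}[error of a grid]\label{lem:grid}
If $s_j<1$ or $0\in K$, then $0\le W_\TT-W_j\le\frac12s_j\nA{\eta^\circ}^2$.
\end{lemma}
\begin{proof}
If $0\in K$ then $W_\TT\le\frac12\nA{\eta^\circ}^2$, so we may assume that $s=s_j<1$. The mesh is then less than one, so the mean $\bar\varphi$ of $\varphi_j$ over $\TT$ equals its mean over $S_j$.

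Fix $\nu\in\RR^n$. Let $q=\ip{\nu}{\varphi_j-\bar\varphi}$, and let $q_*$ be its maximum. The function $q_*-q$ is nonnegative with mean $q_*$. So the coefficient of each $e^{ik\cdot z}$ in $q$ has modulus at most $q_*$. There are at most $a$ frequencies, all of length at most one, so $\|\nabla^2q\|\le aq_*$. Some grid point $z$ is at squared distance at most $a4^{-j}/2$ from a maximum point of $q$. By Taylor's formula,
\[
(1-s)\,q_*\le q(z)\le h_K(\nu)-\ip{\nu}{\bar\varphi}.
\]
Since $\nu$ was arbitrary, the map $\varphi'=\bar\varphi+(1-s)(\varphi_j-\bar\varphi)$ takes all its values in $K$.

The constant part of $\varphi'-\eta^\circ$ equals that of $\varphi_j-\eta^\circ$. Its nonconstant part is a convex combination, with weights $1-s$ and $s$, of the nonconstant parts of $\varphi_j-\eta^\circ$ and $-\eta^\circ$. The two parts are orthogonal, so $\nA{\varphi'-\eta^\circ}^2\le\nA{\varphi_j-\eta^\circ}^2+s\nA{\eta^\circ}^2$.
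\end{proof}

Put $B=4\pi p\,a^2\,\Theta$. This is $n$ times a polylogarithmic function of $\kappa$.

\begin{lemma}[variance of a refinement]\label{lem:variance}
If $0\in K$, then for all $j\ge0$,
\[
\E(W_\TT-W_j)\le B4^{-j}\qquad\text{and}\qquad\Var(W_j-W_{j-1})\le B4^{-j}.
\]
\end{lemma}
\begin{proof}
The first bound follows from Lemma~\ref{lem:grid} and~\eqref{eq:theta}. For the second, note that $W_j$ is half the squared distance from $\eta^\circ$ to a convex set in $(\cP,\nA\cdot)$. Its gradient is therefore $\eta^\circ-\varphi_j$. The Gaussian Poincar\'e inequality, \eqref{eq:nested} and Lemma~\ref{lem:grid} give
\[
\Var(W_j-W_{j-1})\le4\pi p\;\E\nA{\varphi_j-\varphi_{j-1}}^2\le8\pi p\;\E(W_\TT-W_{j-1})\le4\pi p\,s_{j-1}\Theta=B4^{-j}.\qedhere
\]
\end{proof}

\begin{lemma}[cost of a grid]\label{lem:solve}
Let $|S|=m$ and $0<\delta<1/2$. Given $\eta^\circ$ and $\kappa$, we can compute $W_S$ to within $\delta$, and $\varphi_S$ to within $\sqrt{2\delta}$ in the norm $\nA\cdot$, with $O(nm\log(nmu/\delta))$ optimization queries.
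\end{lemma}
\begin{proof}
Let $T\colon\cP\to(\RR^n)^m$ be evaluation at the points of $S$, and let $T^*$ be its adjoint for $\ip\cdot\cdot_A$. By~\eqref{eq:bernstein}, both have norm at most $\sqrt m$. The Lagrangian of the program that defines $W_S$ is
\[
\tfrac12\nA{\varphi-\eta^\circ}^2+\ip{\mu}{T\varphi}-\sum_{i=1}^mh_K(\mu_i),\qquad\mu=(\mu_1,\dots,\mu_m)\in(\RR^n)^m .
\]
The constant map $c$ is strictly feasible, so strong duality holds and the dual optimum is attained. Thus
\begin{equation}\label{eq:dual}
W_S=\tfrac12\nA{\eta^\circ}^2-\min_\mu\Bigl\{\tfrac12\nA{\eta^\circ-T^*\mu}^2+\sum_{i=1}^mh_K(\mu_i)\Bigr\},
\end{equation}
and a minimizer $\mu^*$ satisfies $\varphi_S=\eta^\circ-T^*\mu^*$. Evaluating the Lagrangian at $(c,\mu^*)$ gives $0\le W_S\le u^2/2-\sum_i|\mu_i^*|/\kappa$. So $|\mu^*|\le\kappa u^2$.

We have $\nA{\varphi_S}\le2u$. In the first term inside the braces, replace the function $t^2/2$ of the norm by its tangent line for $t\ge3u$. The objective stays convex and is unchanged near $\mu^*$, so $\mu^*$ is still a minimizer. The objective is now a sum of $m+1$ convex functions, each $3u\sqrt m$-Lipschitz. One of them is explicit and depends on $nm$ coordinates. Each of the others depends on $n$ coordinates, and its first-order oracle is one optimization query. Theorem~\ref{thm:DJLPY}, with $d_*=2nm$, finds a $\delta$-minimizer $\mu$ within the stated number of queries. Its value takes $m$ more.

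Finally, put $\varphi=\eta^\circ-T^*\mu$. At any point $\mu'$ of the segment from $\mu^*$ to $\mu$, the objective exceeds its minimum by at most $\delta$. As long as $\nA{T^*(\mu'-\mu^*)}\le u$, the quadratic term is unmodified, and the excess is at least $\frac12\nA{T^*(\mu'-\mu^*)}^2$. Since $2\delta<u^2$, it follows that $\nA{\varphi-\varphi_S}\le\sqrt{2\delta}$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:upper})]
Scale the body so that $R^2=\varepsilon/5$. This changes the volume by a known factor. Now
\begin{equation}\label{eq:flat}
\bigl|\log\vol K-\tfrac n2\log(2\pi)-\log\gamma(K)\bigr|\le\varepsilon/10 .
\end{equation}
Take $\kappa=CnR/(r\varepsilon)$ with $C$ large. Then $K$ is $\kappa$-bounded and $1/\kappa\le\varepsilon/10$. Let $\ell$ be the least integer with $4^\ell\ge10B/\varepsilon$, and put
\[
N_j=\left\lceil\frac{1000(\ell+1)B}{4^j\varepsilon^2}\right\rceil,\qquad0\le j\le\ell .
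\]
The algorithm is as follows.
\begin{enumerate}
\item For each $j=0,\dots,\ell$, draw $N_j$ fresh independent copies of $\eta^\circ$.
\item For each copy, compute $W_j$ and $W_{j-1}$ to within $\varepsilon/(20(\ell+1))$ by Lemma~\ref{lem:solve}. Let $Y_j$ be the average of the $N_j$ computed differences $W_j-W_{j-1}$.
\item Output $(2\pi)^{n/2}\exp\bigl(-(Y_0+\dots+Y_\ell)/a\bigr)$.
\end{enumerate}

With exact values in step 2, the sum $\sum_jY_j$ has mean $\E W_\ell$. By Lemma~\ref{lem:variance} its variance is at most $\varepsilon^2/1000$, so it is within $\varepsilon/10$ of its mean with probability at least $9/10$. There are four other errors: the inexact solutions, the difference $\E(W_\TT-W_\ell)$, the error in Theorem~\ref{thm:formula}, and~\eqref{eq:flat}. Each is at most $\varepsilon/10$. Thus, with probability at least $9/10$, the logarithm of the output is within $\varepsilon/2$ of $\log\vol K$.

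By~\eqref{eq:u} we have $\E\log u=O(\log\kappa)$. The expected number of queries is therefore
\[
\sum_{j=0}^\ell N_j\cdot\Ot(n4^j)=\Ot\Bigl(\frac{nB}{\varepsilon^2}+n4^\ell\Bigr)=\Ot\Bigl(\frac{n^2}{\varepsilon^2}\Bigr).
\]
Stopping the algorithm at ten times this bound adds at most $1/10$ to the probability of failure.
\end{proof}

\section{The lower bound}\label{sec:lower}

We first describe a family of polytopes whose volume is explicit. Let $d\ge3$. For a vector $b=(b_s)$ indexed by $s\in\{-1,1\}^d$, with entries in $[0,1/d]$, let $Q(b)\subset\RR^d$ be the convex hull of the points $\pm e_l$ and the points $(1+b_s)s/d$. We call the latter \emph{apexes}. Let $\bar b$ be the average of the entries of $b$.

\begin{lemma}\label{lem:pyramids}
$\vol Q(b)=(1+\bar b)\,2^d/d!$.
\end{lemma}
\begin{proof}
We show that the orthant of $s$ contributes $(1+b_s)/d!$. By symmetry, take $s=(1,\dots,1)$. Put $\alpha=d/(1+b_s)-(d-1)$, which lies in $[0,1]$, and consider the linear form $\alpha x_j+\sum_{l\ne j}x_l$. It equals $1$ at the apex of $s$ and is at most $1$ at each $\pm e_l$. At every other apex it is at most $(1+1/d)(d-1)/d<1$. So it is at most $1$ on $Q(b)$.

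It follows that the part of $Q(b)$ in the cone $\{x\ge0:x_j=\min_lx_l\}$ is exactly the simplex whose vertices are $0$, the $e_l$ with $l\ne j$, and the apex of $s$. Its volume is $(1+b_s)/(d\cdot d!)$. Sum over $j$.
\end{proof}

Now put
\[
d=\lceil\log_2(100n/\varepsilon^2)\rceil,\qquad k=\lfloor n/d\rfloor .
\]
Under the assumptions of Theorem~\ref{thm:lower} we have $d\le n$, and so $k\ge n/(2d)$. Place bodies $Q(b^1),\dots,Q(b^k)$ on disjoint blocks of $d$ coordinates of $\RR^n$. Let $K$ be the convex hull of these bodies and of $\pm e_1,\dots,\pm e_n$. It has at most $2n+k2^d$ vertices, and $B(0,1/\sqrt n)\subseteq K\subseteq B(0,1)$.

The gauge $\|\cdot\|_K$ is the sum of the gauges of the blocks and the $\ell_1$ norm of the leftover coordinates. From the identity $n!\vol K=\int e^{-\|x\|_K}dx$ and Lemma~\ref{lem:pyramids},
\begin{equation}\label{eq:product}
\vol K=\frac{2^n}{n!}\prod_{i=1}^k(1+\bar b^i).
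\end{equation}

Label the apexes by pairs $v=(i,s)$. Let $\mathcal D_\lambda$ be the distribution of $K$ when $b^i_s=e^{-E_v}/d$ and the $E_v$ are independent exponential variables of rate $\lambda$. The oracle returns a best point among the $\pm e_l$ and the apexes, and it breaks ties by a fixed order of the labels.

\begin{lemma}[one sample per query]\label{lem:simulate}
The answers to $q$ adaptive queries to a body drawn from $\mathcal D_\lambda$ can be simulated exactly from $q$ independent exponential variables of rate $\lambda$, by a randomized procedure that does not know $\lambda$.
\end{lemma}
\begin{proof}
The simulator keeps a set of \emph{exposed} apexes, for which $E_v$ is known. For every other apex it keeps a number $t_v\ge0$. The invariant is that, conditioned on everything recorded so far, the variables $E_v-t_v$ of the unexposed apexes are independent exponentials of rate $\lambda$. At the start nothing is exposed and all $t_v$ are zero.

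Consider a query $c\ne0$, and let $c^i$ be its $i$th block. Let $y_0>0$ be the largest value of $\ip{c}{\cdot}$ on the points $\pm e_l$ and the exposed apexes. An unexposed apex $v=(i,s)$ has value $(1+e^{-E_v}/d)\,\alpha_v$, where $\alpha_v=\ip{c^i}{s}/d\le y_0$. If $\alpha_v\le0$, it cannot be the answer. Otherwise its value is strictly decreasing in $E_v$. In either case, for $y\ge y_0$ and up to null events,
\[
\text{the value of $v$ is at least $y$}\quad\Longleftrightarrow\quad E_v-t_v\le\tau_v(y).
\]
Here $\tau_v\colon[y_0,\infty)\to[0,\infty]$ is known to the simulator. It is continuous, nonincreasing and piecewise smooth, finite for $y>y_0$, and zero for large $y$. Put $\tau=\sum_v\tau_v$.

By the invariant, with probability $e^{-\lambda\tau(y_0)}$ no unexposed apex reaches $y_0$. The density for the best unexposed apex to be $v$, with value $y>y_0$, is $\lambda|\tau_v'(y)|e^{-\lambda\tau(y)}$.

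So the simulator takes one exponential variable $Z$ of rate $\lambda$. If $Z\ge\tau(y_0)$, it sets $y=y_0$ and returns the best known point. Otherwise it solves $\tau(y)=Z$ and picks $v$ with probability $\tau_v'(y)/\tau'(y)$; both steps are well defined for almost every $Z$. It exposes this apex, with $E_v=t_v+\tau_v(y)$, and returns it. In both cases it adds $\tau_w(y)$ to $t_w$ for each apex $w$ that is still unexposed.

The outcome has the correct distribution. For the apexes still unexposed, the new conditioning is a product of events of the form $E_w>t_w$. Since exponential variables are memoryless, the invariant is preserved.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:lower})]
Put $\delta=100\varepsilon d/k$. If $\delta>1$, the claimed bound is at most a constant, and at least one query is clearly needed. So assume that $\delta\le1$. We compare $\mathcal D_1$ with $\mathcal D_{1+\delta}$.

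Couple the two distributions by dividing each $E_v$ by $1+\delta$. Every $b^i_s$ increases, and its mean increases by
\[
\frac1d\Bigl(\frac{1+\delta}{2+\delta}-\frac12\Bigr)\ge\frac{\delta}{6d}.
\]
The function $\log(1+x)$ has slope between $1/2$ and $1$ on $[0,1]$. By~\eqref{eq:product}, the two means of $\log\vol K$ differ by at least $k\delta/(12d)>8\varepsilon$. Under either distribution the variance of $\log\vol K$ is at most $k2^{-d}\le\varepsilon^2/100$. So $\log\vol K$ is within $\varepsilon$ of its mean with probability at least $0.99$.

A correct output determines $\log\vol K$ to within $2\varepsilon$. Compare its logarithm with the midpoint of the two means. Under each distribution this test is right with probability at least $2/3-0.01$. Hence the two laws of the output are at total variation distance at least $0.3$.

Suppose that the algorithm makes at most $q$ queries. The relative entropy of the exponential law of rate $1$ with respect to that of rate $1+\delta$ is $\delta-\log(1+\delta)\le\delta^2/2$. By Lemma~\ref{lem:simulate} and Pinsker's inequality, $0.3\le\sqrt{q\delta^2/4}$. Therefore
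\[
q\ge\frac{0.36}{\delta^2}=\Omega\Bigl(\frac{n^2}{\varepsilon^2d^4}\Bigr).\qedhere
\]
\end{proof}

\appendix

\section{From the convex program to a sampler}\label{sec:sampling}

The point $\varphi_j(0)$ is close to a sample from $\gamma_K$ in distance, but it need not be close in total variation. Adding Gaussian noise converts the first kind of closeness into the second. We then remove the noise in logarithmically many stages, by the standard device of sampling successive Gaussian observations of the unknown point.

\begin{proof}[Proof (of Theorem~\ref{thm:sampling})]
It is enough to reach total variation distance $O(\varepsilon)$ with the stated expected number of queries. Let $\nu_{y,t}$ be the Gaussian $N(y,tI)$ conditioned on $K$. Put $t_i=2^{-i}R^2/\varepsilon$, and let $\ell$ be the least index with $t_\ell\le\varepsilon^3r^2/n^3$. Then $\ell=O(\log(nR/(r\varepsilon)))$.

\paragraph{An ideal process.}
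Draw $X$ from $\nu_{0,t_0}$, which is within $\varepsilon$ of the uniform distribution on $K$. Put $y_0=0$ and
\[
Z_i=X+\sqrt{t_i}\,\zeta_i,\qquad y_{i+1}=\frac{y_i+Z_i}2,
\]
where the $\zeta_i$ are independent with law $\gamma$. By Bayes' rule, the law of $X$ given $Z_0,\dots,Z_{i-1}$ is $\nu_{y_i,t_i}$. So, given the past,
\begin{equation}\label{eq:step}
\frac{Z_i-y_i}{\sqrt{t_i}}\quad\text{has law}\quad\gamma_{K_i}*\gamma,\qquad\text{where }K_i=\frac{K-y_i}{\sqrt{t_i}} .
\end{equation}
Induction gives $\E|y_i-X|^2\le nt_i$.

The output is $X'=y_\ell+\sqrt{t_\ell}\,\zeta_\ell$. Given $y_\ell$, the law of $X$ is the law of $X'$ conditioned on $K$. So the total variation distance between $X'$ and $X$ is at most $\Pr(X'\notin K)$. With probability at least $1-2\varepsilon$ we have $X\in(1-\varepsilon/n)K$, and then $B(X,\varepsilon r/n)\subseteq K$. Also $\E|X'-X|^2\le2nt_\ell$. By Markov's inequality, $\Pr(X'\notin K)\le4\varepsilon$.

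\paragraph{The simulation.}
Let $\kappa$ be a sufficiently large fixed power of $nR/(r\varepsilon)$, so that $\kappa\ge\ell/\varepsilon$ and $r/\sqrt{t_0}\ge1/\kappa$. For such a $\kappa$, Markov's inequality shows that in the ideal process, with probability at least $1-\varepsilon$, we have $|y_i|+R\le\kappa\sqrt{t_i}$ for all $i<\ell$. The algorithm stops if this condition ever fails. When it holds, $K_i$ is $\kappa$-bounded.

To simulate~\eqref{eq:step}, take the least $j$ with $s_j\Theta\le(\varepsilon/\ell)^2$. Then $4^j=\Ot(n/\varepsilon^2)$. Draw a fresh $\eta^\circ$, and use Lemma~\ref{lem:solve} on the body $K_i$ to compute $\widehat\varphi$ with $\nA{\widehat\varphi-\varphi_j}\le\varepsilon/\ell$. This takes $\Ot(n^2/\varepsilon^2)$ queries in expectation. By~\eqref{eq:bernstein}, \eqref{eq:nested} and Lemma~\ref{lem:grid},
\[
\E|\widehat\varphi(0)-\varphi_\TT(0)|\le\varepsilon/\ell+\sqrt{s_j\Theta}\le2\varepsilon/\ell .
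\]
Use $\widehat\varphi(0)+\zeta$ in place of~\eqref{eq:step}, where $\zeta$ is a fresh standard Gaussian. For a measurable set $D\subseteq\RR^n$, the function $F(x)=\gamma(D-x)$ is smooth, takes values in $[0,1]$, and has first and second derivatives bounded by $1$. By Theorem~\ref{thm:formula},
\[
\bigl|\Pr(\widehat\varphi(0)+\zeta\in D)-(\gamma_{K_i}*\gamma)(D)\bigr|\le\frac1\kappa+\frac{2\varepsilon}\ell\le\frac{3\varepsilon}\ell .
\]
Summing over the $\ell$ stages completes the proof.
\end{proof}

\end{document}
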